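\documentclass[oneside,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\JH}{\mathrm{JH}}
\newcommand{\Adm}{\mathrm{Adm}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sm}{\mathrm{ss}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
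\newcommand{\rbar}{\overline r}
\newcommand{\rhobar}{\overline\rho}
\newcommand{\osig}{\overline\sigma}
\newcommand{\tw}{\widetilde w}
\newcommand{\tz}{\widetilde z}
\newcommand{\tW}{\widetilde W}

\title{Serre weight conjectures for $\GSp_4$: the wildly ramified case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Serre weights of automorphic Galois representations valued in $\GSp_4$ that satisfy the Taylor--Wiles conditions and have $8$-generic semisimplification at places above $p$. Wild ramification is allowed. This extends the theorem of Le--Le Hung--Lee, which treats tamely ramified $9$-generic representations. As an application, we prove a modularity lifting theorem with no tameness hypothesis on the residual representation, over any totally real field in which $p$ is unramified.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
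\tableofcontents

\section{Introduction}

\subsection{The main result}
The conjectures of \cite{HT,GHS} give a combinatorial list of the Serre weights of a mod $p$ Galois representation valued in $\GSp_4$ that is tame above $p$. For a wildly ramified representation the weights depend on extension classes. They are expected to be governed by the cycles of the Breuil--M\'ezard conjecture; see \cite[\S3]{GHS} and \cite[Conjecture 1.6.2]{MLM}. We prove this for $\GSp_4$ in the generic case, with explicit cycles.

Let $F$ be a totally real field in which $p$ is unramified, and let $\rbar:G_F\to\GSp_4(\overline\F_p)$ be automorphic. As in \cite{LLHL}, $W(\rbar)$ is the set of Serre weights $\sigma$ such that $\rbar$ occurs in the \'etale cohomology, with coefficients in $\sigma^\vee$, of a Hilbert--Siegel modular variety of level prime to $p$. Write $\rbar_p=(\rbar|_{G_{F_v}})_{v|p}$. Its semisimplification $\rbar_p^{\sm}$ is tame, so it has a predicted set of weights $W^?(\rbar_p^{\sm})$.

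We view $\rbar_p$ as a point of the product over $v|p$ of the reduced Emerton--Gee stacks for $\GSp_4$. The irreducible components $\cC_\sigma$ of this product are indexed by Serre weights \cite{Lee}. Let $C_0\uparrow C_1\uparrow C_2\uparrow C_3$ be the $p$-restricted alcoves. For $\sigma=F(\lambda)$, set
\begin{equation}\label{eq:Z}
\cZ_\sigma=\sum_{\lambda'}\cC_{F(\lambda')}.
\end{equation}
The sum runs over the $\lambda'$ such that, at each embedding $j$, either $\lambda'_j=\lambda_j$, or $\lambda_j\in C_2$ and $\lambda'_j$ is the weight in $C_0$ linked to $\lambda_j$. Let $|\cZ_\sigma|$ be the support of this cycle.

\begin{thm}[Theorem \ref{thm:SWC}]\label{thm:main}
Suppose that $\rbar$ is automorphic and satisfies the Taylor--Wiles conditions, and that $\rbar_p^{\sm}$ is $8$-generic. Then
\[
W(\rbar)=\{\sigma\in W^?(\rbar_p^{\sm})\mid \rbar_p\in|\cZ_\sigma|\}.
\]
If $\rbar_p$ is tame, this set is $W^?(\rbar_p)$.
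\end{thm}

\begin{rmk}
\begin{enumerate}
\item The main theorem of Le--Le Hung--Lee \cite{LLHL} is the case where $\rbar_p$ is tame and $9$-generic. We use their global setup, but not that theorem.
\item One cannot replace $\cZ_\sigma$ by $\cC_\sigma$. If $\rbar_p$ lies on a single component $\cC_{F(\lambda)}$ and all $\lambda_j\in C_0$, then $\rbar$ has exactly $2^{[F:\Q]}$ weights.
\item For $F=\Q$ and generic linked weights $\lambda_i\in C_i$, Ortiz \cite{Or} proved that modularity of $F(\lambda_0)$ implies that of $F(\lambda_1)$ or $F(\lambda_2)$. Under our hypotheses $F(\lambda_2)$ always occurs.
\item We do not treat non-generic $\rbar_p$, or fields in which $p$ ramifies. Like \cite{Lee,LLHL}, we rely on Arthur's classification for $\GSp_4$ \cite{GTa}.
\end{enumerate}
\end{rmk}

\subsection{Previous methods}
Serre weights can be read off from Taylor--Wiles patched modules once their supports on potentially crystalline deformation rings $R^{\eta,\tau}_{\rhobar}$ are known. For $\GL_3$ and generic tame $\tau$, these rings are domains even for wild $\rhobar$, and this settles the generic conjecture \cite{GL3}. Bartlett--Le Hung--Levin \cite{BLHL} have since gone further in dimension three using potential diagonalizability.

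For $\GL_n$ and $\GSp_4$, the papers \cite{MLM,Lee} prove the domain property for tame $\rhobar$ under an inexplicit genericity condition. The paper \cite{LLHL} avoids that condition by joining the predicted weights through chains of components. Both arguments use that a tame $\rhobar$ is a torus fixed point of a local model, and a wild $\rhobar$ is not.

\subsection{Methods}
Our proof has three steps.

First, we show that the patched module of a generic type is either zero or supported on every component at $p$. A lift of $\rhobar$ has a lattice with reduction $\rhobar^{\sm}$. As observed in \cite[Lemma 1.4.1]{BLGGT}, different lattices lie on one component after restriction to an open subgroup. So if the deformation ring of $\rhobar^{\sm}$ is a domain, all components of the deformation ring of $\rhobar$ merge after a solvable base change. Automorphy then passes from one to another.

Second, we show that the relevant patched modules are nonzero. We pass to the Hodge type $2\eta$, where the reduction of a single type contains all of $W^?(\rhobar^{\sm})$. Its patched module is therefore nonzero, and has full support. A Breuil--M\'ezard identity, used as in \cite{Ki}, then forces full support for the types of Hodge type $\eta$ that occur in it.

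Third, we prove the local results that these steps require, namely the domain property at $\rhobar^{\sm}$ and the cycle identities, under an explicit genericity condition. The contracting torus action of \cite{MLM} gives a finite map from a chart of the potentially crystalline stack to a polydisc. We show that the preimage of a small polydisc has good reduction. This compares the chart with a degeneration of the flag variety in characteristic $p$. We compute the latter by equivariant localization, an idea due to Feng--Le Hung \cite{FLH}.

\subsection{Application}
The next theorem extends the modularity lifting theorem of \cite[\S4.5]{LLHL}. That result requires $F=\Q$, a tame $9$-generic $\rbar_p$, and a $(2h_\lambda+6)$-generic type.

\begin{thm}[Theorem \ref{thm:MLT}]
Let $\rbar$ be as in Theorem \ref{thm:main}. Let $r$ be a $\GSp_4$-valued lift that is unramified almost everywhere and potentially crystalline of type $(\lambda+\eta,\tau)$ above $p$, where $\lambda$ is dominant and $\tau$ is tame and $(h_\lambda+5)$-generic. Then $r$ is automorphic.
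\end{thm}

\subsection{Notation}
We keep the conventions of \cite{LLHL}. The coefficient ring $\cO$ has uniformizer $\varpi$ and residue field $\F$, and is enlarged when necessary. The set of embeddings is $\cJ$. We use the same symbols for objects attached to $\GSp_4$ and for their $\cJ$-fold products. Local statements are made for one unramified extension $K/\Q_p$ of degree $f$. They extend to $F\otimes\Q_p$ by taking products.

We have $X^*(T)=\Z^3$ and $\eta=(2,1;0)$. A character of $T$ is a cocharacter of the dual torus $T^\vee\subset\GL_4$, so it has four \emph{entries}. Put $h_\lambda=\max_\alpha\langle\lambda,\alpha^\vee\rangle$; thus $h_\eta=3$. Let $W\subset W_a\subset\tW=W_a\rtimes\Omega$ be the finite, affine and extended affine Weyl groups. Let $\tW^+\supset\tW_1^+$ be the dominant and the restricted elements, and put $\tw_h=w_0t_{-\eta}$. The restricted alcoves are $A_0,\dots,A_3$, and $\Adm(\lambda)$ is the admissible set. For $\tz=t_\nu w$ we write $\tz^*$ for the matrix $w^{-1}v^\nu$.

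A lowest alcove presentation $(s,\mu)$ of a tame inertial type $\tau$ is \emph{$n$-generic} if $n<\langle\mu+\eta,\alpha^\vee\rangle<p-n$ for all $\alpha>0$. We put $\tw(\tau)=t_{\mu+\eta}s$ and $\tw(\rhobar,\tau)=\tw(\tau)^{-1}\tw(\rhobar)$. A representation $\rhobar$ is $n$-generic if $\rhobar^{\sm}|_{I_K}$ has an $n$-generic presentation. The Deligne--Lusztig representation attached to $\tau$ is $\sigma(\tau)$. We write $\sigma^\circ(\lambda,\tau)$ for a lattice in its tensor product with the dual Weyl module $W(\lambda)$, and $\osig(\lambda,\tau)$ for the reduction. We omit $\lambda$ when it is zero.

\section{Representation theory}

\subsection{Alcoves}
Project $X^*(T)\otimes\mathbf R$ to the plane by $(a,b;c)\mapsto(a,b)$. The alcoves become the triangles obtained by cutting the unit squares along both diagonals. We specify an alcove by the center $c$ of its square and the unit vector $u$ pointing from $c$ towards its longest side. Thus $A_0$ has $c=(\frac12,\frac12)$ and $u={\downarrow}$.

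For $\omega\in\Z^2$ and an alcove $Z$, put $d(\omega,Z)=i$ if $Z\in\omega+WA_i$ with $0\le i\le3$. Otherwise put $d(\omega,Z)=\infty$. Let $x$ be the component of $\omega-c$ along $u$, and let $y$ be the absolute value of its other component. Then $d(\omega,Z)=0,1,2,3$ exactly when
\begin{equation}\label{eq:d}
(x,y)=(\tfrac12,\tfrac12),\quad(-\tfrac12,\tfrac12),\quad(\tfrac32,\tfrac12),\quad(-\tfrac12,\tfrac32),
\end{equation}
respectively. The two vertices with $d(\omega,A_0)=3-k$ are $P_k$ and its mirror image $P'_k$ under $(a,b)\mapsto(1-a,b)$, where
\[
P_0=(-1,1),\quad P_1=(0,-1),\quad P_2=(0,1),\quad P_3=(0,0).
\]
For $i\le k$, let $Z_{k,i}$ be the alcove with $d(P_k,Z_{k,i})=i$ in the Weyl chamber at $P_k$ opposite to the one containing $A_0$.

\begin{lemma}\label{lem:table}
The following table gives $Z_{k,i}$ and all vertices $\omega\ne P_k$ with $d(\omega,Z_{k,i})+d(\omega,A_0)\le3$. Equality holds for each vertex listed.
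\[
\begin{array}{c|c|c|c||c|c|c|c}
(k,i)&2c&u&\omega&(k,i)&2c&u&\omega\\ \hline
(0,0)&(-3,3)&\downarrow&\text{none}&(2,0)&(-1,3)&\rightarrow&P_2'\\
(1,1)&(-1,-3)&\downarrow&\text{none}&(3,3)&(-3,-1)&\downarrow&\text{none}\\
(1,0)&(-1,-3)&\rightarrow&\text{none}&(3,2)&(-3,-1)&\rightarrow&\text{none}\\
(2,2)&(-1,5)&\downarrow&\text{none}&(3,1)&(-1,-1)&\leftarrow&P_1\\
(2,1)&(-1,3)&\uparrow&\text{none}&(3,0)&(-1,-1)&\uparrow&P_1,P_2
\end{array}
\]
\end{lemma}
\begin{proof}
Test the eight vertices $P_l,P'_l$ against \eqref{eq:d}.
\end{proof}

\subsection{Types and weights}\label{sec:types}
We recall two parameterizations from \cite[\S2]{MLM} and \cite{DLR}, in the form given in \cite[\S2.2]{LLHL}. Let $\tau$ and $\rhobar$ be tame with $3$-generic presentations. Write $F_{(\tw,\omega)}$ for the Serre weight with lowest alcove presentation $(\tw,\omega)$. Then
\begin{align*}
\JH(\osig(\tau))&=\{F_{(\tw_1,\,\tw(\tau)\tw_2^{-1}(0))}\mid \tw_1\in\tW_1^+,\ \tw_2\in\tW^+,\ \tw_2\uparrow\tw_h\tw_1\},\\
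W^?(\rhobar)&=\{F_{(\tw_1,\,\tw(\rhobar)\tw'^{-1}(0))}\mid \tw_1\in\tW_1^+,\ \tw'\in\tW^+,\ \tw'\uparrow\tw_1\}.
\end{align*}
In each case the pair is unique up to central translation.

Label a weight in $\JH(\osig(\tau))$ by $(\omega_j,m_j)_{j\in\cJ}$, where $\omega_j\in\Z^2$ is the image of $\tw_{2,j}^{-1}(0)$ and $\tw_{1,j}(A_0)=A_{m_j}$. We have $\tw_h(A_m)=A_{3-m}$, and the dominant alcoves below $A_m$ are $A_0,\dots,A_m$. So the possible labels at each $j$ are the twenty pairs $(P_k,m)$ and $(P_k',m)$ with $m\le k$. Changing only the $m_j$ gives linked weights.

Suppose that $\tw(\rhobar,\tau)\in t_\eta W_a$, so that the presentations are compatible, and put $Z_j=\tw(\rhobar,\tau)_j(A_0)$. Comparing the two parameterizations gives
\begin{equation}\label{eq:W?}
(\omega_j,m_j)_j\in W^?(\rhobar)\iff d(\omega_j,Z_j)\le m_j\text{ for all }j.
\end{equation}

Let $m_\lambda(\nu)$ be the multiplicity of the weight $\nu$ in $W(\lambda)$. Define $\tau_\nu$ by $\tw(\tau_\nu)=t_\nu\tw(\tau)$. We will use the standard identity of Brauer characters
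\begin{equation}\label{eq:tensor}
[\osig(\lambda,\tau)]=\sum_\nu m_\lambda(\nu)[\osig(\tau_\nu)].
\end{equation}

Now let $\rhobar$ be tame with an $8$-generic presentation $(s,\mu)$. Call a type with a presentation \emph{admissible} if $\tw(\rhobar,\tau)\in\Adm(\eta)$. In that case
\begin{equation}\label{eq:close}
\tw(\tau)=t_{\mu+\eta-\nu}s'\quad\text{with $s'\in W$ and $\nu$ a weight of $W(\eta)$}.
\end{equation}
In particular, admissible types are $5$-generic.

\begin{lemma}\label{lem:comb}
\begin{enumerate}
\item For each $\sigma\in W^?(\rhobar)$ and $s'\in W$, there is an admissible $\tau$ with Weyl part $s'$ such that $\sigma\in\JH(\osig(\tau))$.
\item Let $(x_\sigma)_{\sigma\in W^?(\rhobar)}$ be elements of an abelian group. Suppose that their sum over $W^?(\rhobar)\cap\JH(\osig(\tau))$ vanishes for each admissible $\tau$. Then all $x_\sigma$ vanish.
\end{enumerate}
\end{lemma}
\begin{proof}
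Let $\sigma$ correspond to $(\tw',\tw_1)$. For $w\in W$, define $\tau$ by $\tw(\rhobar,\tau)=(\tw_h\tw_1)^{-1}w\tw'$. In the Bruhat order this element lies below the reduced product $(\tw_h\tw_1)^{-1}w_0\tw_1=\tw_1^{-1}t_\eta\tw_1$, so $\tau$ is admissible. The weight $\sigma$ is the constituent of $\osig(\tau)$ given by $(\tw_1,\tw_h\tw_1)$. As $w$ varies, the Weyl part of $\tau$ takes all values. This proves (1).

For (2) we induct on the defect $\ell(\tw_1)-\ell(\tw')$, as in \cite[\S8.6]{MLM}. Take $w=w_0$. At each $j$, up to the mirror symmetry, $\sigma$ has label $(P_k,k)$ and $Z_j=Z_{k,i}$, where $k=\ell(\tw_{1,j})$ and $i=\ell(\tw'_j)$. A weight satisfying \eqref{eq:W?} has defect $\sum_j(m_j-d(\omega_j,Z_j))$. By Lemma \ref{lem:table}, every such weight other than $\sigma$ has smaller defect than $\sigma$.
\end{proof}

\section{Local models}

\subsection{Background}\label{sec:background}
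Fix a regular dominant $\kappa$ with entries in $[0,h]$, and a tame type $\tau$ with an $(h+2)$-generic presentation $(s,\mu)$. In particular $h<p$. Let $a_j$ be the diagonal matrix $s_j^{-1}(\mu_j+\eta_j)\bmod p$. Let $\cX^{\kappa,\tau}$ be the potentially crystalline stack for $\GSp_4$.

Let $\Fl=\mathcal I\backslash\GSp_4(\F(\!(v)\!))$ be the affine flag variety. Let $\widetilde\Fl\to\Fl$ be the $T^\vee$-torsor obtained by replacing the Iwahori group $\mathcal I$ by its pro-unipotent radical. The Pappas--Zhu Grassmannian over $\cO[t]$ has an affine flag variety as its fiber at $t=0$. Where $t$ is invertible, it is the affine Grassmannian at $v=t$.

For $\tz\in\Adm(\kappa_j)$ with $\tz^*=wv^\nu$, the part of this Grassmannian of height in $[0,h]$ has an affine open chart $U(\tz)$ \cite[\S3.1]{Lee}. It parameterizes the symplectic similitudes $A$ with polynomial entries in $v$ such that:
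\begin{itemize}
\item $A$ is upper triangular modulo $v$;
\item $\det A=(v-t)^{\sum\nu_l}$, and $A^\dagger=(v-t)^hA^{-1}$ is polynomial;
\item $\deg A_{il}\le\nu_l$, with strict inequality if $i<w(l)$;
\item the coefficient of $v^{\nu_l}$ in $A_{w(l)l}$ is the corresponding entry $\pm1$ of $w$.
\end{itemize}
For a polynomial matrix $b$, consider the condition
\begin{equation}\tag{$\nabla_b$}
\Bigl(v\frac{dA}{dv}+Ab\Bigr)A^\dagger=(v-t)^{h-1}H,
\end{equation}
where $H$ is required to be polynomial and upper triangular modulo $v$. Let $\Fl^{a_j}\subset\Fl$ be the reduced locus of points of height in $[0,h]$ satisfying $(\nabla_{a_j})$ with $t=0$. Put $\Fl^a=\prod_j\Fl^{a_j}$. For a tuple $\tz$, let $U(\tz)$ be the product of the $U(\tz_j)$ over $\cO[t]$.

We use the following results. Those from \cite{Lee} are recalled for $\kappa=\eta$ in \cite[\S3.1]{LLHL}.

\begin{enumerate}
\item[(F1)] \cite[\S\S4.2--4.4]{Lee} Breuil--Kisin modules give a $T^{\vee,\cJ}$-torsor $\widetilde\cX\to\cX^{\kappa,\tau}_\F$ with $\widetilde\cX$ closed in $\widetilde\Fl^\cJ$. The stack $\cX^{\kappa,\tau}$ has an open cover indexed by $\tz\in\Adm(\kappa)$. Over each open there is a $T^{\vee,\cJ}$-torsor $\operatorname{Spf}R(\tz)$, closed in the $p$-adic completion of $T^{\vee,\cJ}\times U(\tz)_{t=-p}$. Its special fiber is the corresponding open part of $\widetilde\cX$. The ring $R(\tz)$ is $\cO$-flat, and $R(\tz)[1/p]$ is zero or regular of pure dimension $7f$. At its points, the universal matrices $A_j$ have elementary divisors $(v+p)^{\kappa_j}$.
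\item[(F2)] \cite[\S4.3]{Lee}, \cite[\S\S5.4, 5.5, 7.2]{MLM} The \'etale $\varphi$-module of a point has Frobenius matrices $A_j\tw(\tau)_j^*$. It determines the mod $p$ Galois representation. Semisimple representations lie over torus fixed points of $\Fl^\cJ$.
\item[(F3)] \cite[Theorem 3.5.1]{Lee} The intersection of $\Fl^{a_j}$ with the Schubert cell of an element $\tz^*$ of height in $[0,h]$ is an affine space. Its dimension is $4$ minus the number of strips $0<\langle x,\alpha^\vee\rangle<1$, $\alpha>0$, that contain $\tz(A_0)$. Write $S^{a_j}(\tz)$ for its closure.
\item[(F4)] \cite[\S3.1]{LLHL} Let $\kappa=\eta$. If the preimage of $\prod_jS^{a_j}(\tw_{2,j}^{-1}w_0\tw_{1,j})$ is a component of $\widetilde\cX$, it lies over $\cC_\sigma$, where $\sigma\in\JH(\osig(\tau))$ is given by $(\tw_1,\tw_2)$. Every component is of this form. Each factor is the right translate by $(\tw_{2,j}^{-1})^*$ of $S^{a'_j}(w_0\tw_{1,j})$, where $a'_j$ is the corresponding transform of $a_j$ \cite[Proposition 3.5.9]{Lee}.
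\end{enumerate}

\subsection{The monodromy condition}
The following estimate sharpens \cite[Proposition 7.1.10]{MLM} on the potentially crystalline locus. The gain comes from using that the connection has only a simple pole there.

\begin{lemma}\label{lem:mon}
Over $R=R(\tz)$, the matrix $A_j$ satisfies $(\nabla_b)$ for some
\[
b=\widetilde a_j+\sum_{k=1}^{h-1}p^{h+2-k}B_{j,k}v^k,\qquad B_{j,k}\in\mathrm{Mat}_4(R),
\]
where $\widetilde a_j$ is a diagonal matrix over $\Z_p$ lifting $a_j$.
\end{lemma}
\begin{proof}
Kisin's derivation preserves the Breuil--Kisin module over the open unit disc \cite[\S7.1]{MLM}. Normalize it to lie over $v\,d/dv$, and let $-N_j$ be its matrices in the bases of (F2). Then $(v+p)N_j$ is holomorphic on $|v|<|p|^{1/p}$ with coefficients in $R[1/p]$, and $N_j(0)$ is upper triangular. Commutation with Frobenius reads
\[
N_j=\Bigl(v\frac{dA_j}{dv}+A_jb_j\Bigr)A_j^{-1},\qquad
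b_j=s_j^{-1}(\mu_j+\eta_j)+p\,\Ad(s_j^{-1}v^{\mu_j+\eta_j})\varphi(N_{j-1}).
\]
The matrix $\widetilde a_j=b_j(0)$ is diagonal. It is the diagonal part of $N_j(0)$, because $A_j(0)$ is upper triangular. Hence $\widetilde a_j=s_j^{-1}(\mu_j+\eta_j+p\widetilde a_{j-1})$, so $\widetilde a_j$ is defined over $\Z_p$ and lifts $a_j$.

Put $Q_j=(v+p)(N_j-\widetilde a_j)$, which is strictly upper triangular modulo $v$. Then
\[
B_j:=b_j-\widetilde a_j=\frac p{v^p+p}\Ad(s_j^{-1}v^{\mu_j+\eta_j})\varphi(Q_{j-1}).
\]
Give $R[1/p]$ the norm with unit ball $R$. Let $\|\cdot\|$ be the Gauss norm of radius $r=|p|^{1/h}$, so that $r^p<|p|\le r$. The factor $p/(v^p+p)$ has norm one. Apart from this factor, each entry of $B_j$ is $\pm v^n\varphi(q)$ or $\pm v^n\varphi(q/v)$, where $q$ is an entry of $Q_{j-1}$. The second form is used on and below the diagonal of $Q_{j-1}$, where $v\mid q$. By genericity $n\ge h+3$ in both cases. So $v^{h+3}$ divides $B_j$, and $\|B_j\|\le r^{h+2}\|Q_{j-1}\|$.

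On the other hand, $A_j$ and $A_j^\dagger$ are integral, so $\|Q_j\|\le r^{1-h}\max(1,\|B_j\|)$. Thus $\beta=\max_j\|B_j\|$ satisfies $\beta\le r^3\max(1,\beta)$, which forces $\beta\le r^3$. The Gauss norm of $B_j$ at radius $|p|$ is therefore at most $(|p|/r)^{h+3}r^3=|p|^{h+2}$. In other words, $B_j$ has entries in $p^{h+2}R\langle v/p\rangle$.

Replace $B_j$ by its remainder modulo $v(v+p)^{h-1}$. This gives $b$ of the stated form, and keeps $(v\,dA_j/dv+A_jb)A_j^\dagger$ divisible by $(v+p)^{h-1}$. The quotient $H$ is integral since the divisor is monic. Finally, $H(0)=pA_j(0)\widetilde a_jA_j(0)^{-1}$ is upper triangular.
\end{proof}

\subsection{Comparison with equal characteristic}
Over $\F[t^{\pm1}]$, the condition $(\nabla_{a_j})$ cuts out a copy of the flag variety of $\GSp_4$, as a scheme, in the Schubert cell of type $\kappa_j$ (cf.~\cite[Proposition 3.3.4]{MLM}). Indeed, a point of the cell is represented by $(v-t)^{\kappa_j}ug$, where $g$ represents a flag and $u\equiv1\bmod(v-t)$ is lower unipotent. The condition determines the coefficients of $(v-t)^k$ in $u$ recursively, by dividing by $kt$ with $0<k<h$.

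Let $M_j$ be the closure of this locus over $\F[t]$. It is flat and projective, so its fiber at $t=0$ is connected. This fiber is supported in $\Fl^{a_j}$. Let $\cE(\kappa_j,a_j)$ be its cycle. Let $M$ be the product of the $M_j$ over $\F[t]$. Its fiber at $t=0$ has cycle $\cE(\kappa,a)=\prod_j\cE(\kappa_j,a_j)$.

\begin{thm}\label{thm:compare}
\begin{enumerate}
\item If $\rhobar$ is semisimple, then $R^{\kappa,\tau}_{\rhobar}$ is a domain or zero.
\item The cycle of $\widetilde\cX$ is the pullback of $\cE(\kappa,a)$.
\end{enumerate}
\end{thm}

Part (1) is proved in \cite{Lee} under an inexplicit genericity condition.

\begin{proof}
Until Step 6, fix $\tz$ with $R=R(\tz)\ne0$. Choose $c_0\in\cO$ with $c_0^4=-p$. The factor $T^{\vee,\cJ}$ in (F1) does not affect $(\nabla_b)$, so we write $A$ for the $U(\tz)$-component.

\emph{Step 1: rescaling.} Give $t$ degree $4$, and give the coefficient of $v^k$ in $A_{il}$ degree $4(\nu_l-k)+i-w(l)$. All coordinates of $U(\tz)$ then have positive degree. This grading comes from the $\mathbf G_m$-action
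\[
c\cdot(t,A)=\bigl(c^4t,\ \mathrm{diag}(c^i)\,A(c^{-4}v)\,D_c\bigr),\qquad D_c=\mathrm{diag}(c^{4\nu_l-w(l)}).
\]
If $A$ satisfies $(\nabla_b)$, then $c^{-1}\cdot A$ satisfies the same condition for $\Ad(D_c)b(c^4v)$.

Take $b$ from Lemma \ref{lem:mon}, and let $|c_0|\le|c|\le1$. For $0<k<h$, the coefficient of $v^k$ in $\Ad(D_c)b(c^4v)$ has norm at most
\[
|p|^{h+2-k}|c|^{4k-4h-3}\le|p|^{5/4}.
\]
If $c^{-1}\cdot A$ is integral over a flat algebra, then so are the corresponding $A^\dagger$ and $H$, since they are obtained by dividing by monic polynomials. In that case the reduction of $c^{-1}\cdot A$ satisfies $(\nabla_a)$.

\emph{Step 2: a finite map.} Put $Y=U(\tz)\cap\Fl^a$. It is $\mathbf G_m$-stable, and has dimension at most $4f$ by (F3). By Step 1 with $c=1$, $\Spec R/\varpi$ is supported in $T^{\vee,\cJ}\times Y$. Its components are thus of the form $T^{\vee,\cJ}\times C$, with $C$ a $4f$-dimensional component of $Y$.

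By graded Noether normalization, there are homogeneous polynomials $x_1,\dots,x_{4f}$ over $\cO$ whose only common zero on $Y$ is the origin. Let $\Lambda$ be the $p$-adic completion of $\cO[T^{\vee,\cJ}][x_1,\dots,x_{4f}]$. Then $R$ is finite over $\Lambda$. Since $R$ is reduced and equidimensional of the same dimension as $\Lambda$, it is torsion free over $\Lambda$. By the graded Nakayama lemma, $M(\tz)=M\cap U(\tz)$ is finite over $\F[t,x_1,\dots,x_{4f}]$. Its fiber $M_1$ at $t=1$ is open in a product of flag varieties.

\emph{Step 3: the preimage of a small polydisc.} Let $A$ be a point of $R[1/p]$ with $|x_i(A)|\le|c_0|^{\deg x_i}$ for all $i$. We claim that $c_0^{-1}\cdot A$ is integral. If not, choose $c$ with $|c|$ minimal such that $c^{-1}\cdot A$ is integral; then $|c_0|<|c|\le1$. By Step 1, the reduction of $c^{-1}\cdot A$ is a point of $Y$. It is not the origin, and all the $x_i$ vanish on it. This is a contradiction.

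Adjoin the coordinates of $c_0^{-1}\cdot A$ to $R$ inside $R[1/p]$, and let $R^\flat$ be the $p$-adic completion. Define $\Lambda^\flat$ in the same way from the $c_0^{-\deg x_i}x_i$. The claim is an equality of affinoid subdomains, so
\begin{equation}\label{eq:core}
R^\flat[1/p]=R\otimes_\Lambda\Lambda^\flat[1/p].
\end{equation}
In particular, $R^\flat/\varpi$ has dimension $7f$.

The matrices $c_0^{-1}\cdot A_j$ give an $R^\flat$-point of the closed Schubert variety of type $\kappa$ at $t=1$. Over a field, if a matrix with elementary divisors $(v-1)^{\kappa'}$ satisfies $(\nabla_b)$, then the eigenvalues of $H(1)$ are the entries of $\kappa'$. Apply this in characteristic $0$ and in characteristic $p$. Since $h<p$, it follows that $\Spec R^\flat/\varpi$ maps into the open cell.

By Step 1, $\Spec R^\flat/\varpi$ is then a closed subscheme of $T^{\vee,\cJ}\times M_1$. The latter is therefore nonempty, and is integral of dimension $7f$. Hence
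\begin{equation}\label{eq:good}
\Spec R^\flat/\varpi=T^{\vee,\cJ}\times M_1.
\end{equation}

\emph{Step 4: proof of (1).} By (F1) and (F2), it suffices to show that the completion $\widehat R$ of $R$ at a point $(D,\tz^*)$ is a domain. Lift $D$ to $\widetilde D\in T^{\vee,\cJ}(\cO)$. Every irreducible component of $\Spec\widehat R$ is finite and surjective over the completion of $\Lambda$ at $(D,0)$. So it has a characteristic zero point above $(\widetilde D,0)$.

By \eqref{eq:core}, all these points factor through the fiber $R^\flat_{\widetilde D}$ of $R^\flat$ over $\widetilde D$. By \eqref{eq:good}, this fiber is $\cO$-flat with integral reduction, so it is a domain. The map $R\to R^\flat_{\widetilde D}$ sends the maximal ideal of $(D,\tz^*)$ into $(\varpi)$, so it extends to $\widehat R$. Thus one irreducible subset of $\Spec\widehat R[1/p]$ meets every component. The components are disjoint because $\widehat R[1/p]$ is regular, so there is only one.

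\emph{Step 5: the cycles agree on the chart.} Let $g$ be a homogeneous polynomial over $\cO$ of degree $\gamma$. Let $\Theta(X)\in\Lambda[X]$ be the characteristic polynomial of $g$ on $R\otimes_\Lambda\mathrm{Frac}(\Lambda)$, and let $\delta$ be its degree. Give $X$ degree $\gamma$. Localizing at the prime $(\varpi)$ gives
\[
\Theta\bmod\varpi=\prod_C\Theta_C^{e_C}.
\]
Here $e_C$ is the multiplicity of $T^{\vee,\cJ}\times C$ in $\Spec R/\varpi$, and $\Theta_C$ is the characteristic polynomial of $g$ on $\F(C)$ over $\F(x_1,\dots,x_{4f})$. This product is homogeneous of degree $\gamma\delta$.

By \eqref{eq:core}, the characteristic polynomial $\Theta^\flat$ of $c_0^{-\gamma}g$ over $\Lambda^\flat$ is obtained from $\Theta$ by multiplying its part of degree $n$ by $c_0^{n-\gamma\delta}$. So $\Theta$ and $\Theta^\flat$ have the same part of degree $\gamma\delta$.

Let $\Theta_M$ be the characteristic polynomial of $g$ on $M(\tz)$ over $\F[t,x_1,\dots,x_{4f}]$; it is homogeneous. By \eqref{eq:good}, $\Theta^\flat\bmod\varpi=\Theta_M|_{t=1}$. The part of degree $\gamma\delta$ of this polynomial is $\Theta_M|_{t=0}=\prod_C\Theta_C^{e'_C}$, where $e'_C$ is the multiplicity of $C$ in $\cE(\kappa,a)$. Therefore
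\[
\prod_C\Theta_C^{e_C}=\prod_C\Theta_C^{e'_C}.
\]
Choose $g$ vanishing on one $C$ and on no other. Comparing orders of vanishing at $X=0$ gives $e_C=e'_C$.

\emph{Step 6: proof of (2).} By Step 5, each component of $\widetilde\cX$ lies over a component of $\cE(\kappa,a)$ with the same multiplicity. It remains to see that every component of $\cE(\kappa,a)$ occurs in this way.

At least one occurs, because $\cX^{\kappa,\tau}$ is nonempty: extend $\tau$ to a representation valued in the normalizer of $T^\vee$, and twist by a cocycle built from Lubin--Tate characters. Suppose that $C$ occurs and meets another component $C'$. The projective torus-stable variety $C\cap C'$ contains a fixed point $\tz^*$. Then $R(\tz)\neq0$, so $C'$ occurs by Step 5. We conclude because the support of $\cE(\kappa,a)$ is connected.
\end{proof}

\subsection{Torus fixed points}
In this subsection we fix one embedding, drop $j$, and work over $\overline\F$. The torus $T^\vee\cap\mathrm{Sp}_4$ acts on $\Fl$ by right translation. In each connected component of $\Fl$, we identify the fixed point $\tz^*$ with the alcove $\tz(A_0)$.

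A stable four-dimensional cycle $C$ has an equivariant multiplicity $\epsilon_Z(C)$ at each fixed point $Z$ \cite[\S4]{Br}. These are the coefficients of $C$ in the localized equivariant Chow group. At a smooth point, $\epsilon_Z$ is the inverse of the product of the tangent weights. Equivariant multiplicities are compatible with proper pushforward and with specialization.

Let $\Delta$ be the product of the positive roots of the dual group, and put $\cl(C)=\Delta\sum_Z\epsilon_Z(C)[Z]$. Specializing from the flag variety gives
\begin{equation}\label{eq:class}
\cl(\cE(\kappa,a))=\sum_{w\in W}\sgn(w)[w\kappa+A_0].
\end{equation}
The map $\cl$ is injective on four-dimensional cycles in a connected component of $\Fl^a$. Indeed, by (F3), $S^a(\tz)$ is smooth at $\tz^*$, and its other fixed points are smaller in the Bruhat order.

Let $\sgn(Z)=\pm1$ be the parity of the number of walls between $Z$ and $A_0$. For $\omega\in\Z^2$, let $|\omega|$ be the sum of its coordinates. Then $\sgn(\omega+Z)=(-1)^{|\omega|}\sgn(Z)$. For $\kappa=\eta$, let $S(\omega,m)$ be the variety in (F4) with label $(\omega,m)$. The fixed points in the next proposition are known \cite[\S3.1]{LLHL}; we also need the multiplicities.

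\begin{prop}\label{prop:mult}
The fixed points of $S(\omega,m)$ are the alcoves $Z$ with $d(\omega,Z)\le m$. The coefficient of such a $Z$ in $\cl(S(\omega,m))$ is $(-1)^{m+|\omega|}\sgn(Z)$, except that it is $0$ when $m=2$ and $d(\omega,Z)=0$.
\end{prop}
\begin{proof}
By (F4), we may translate on the right, and on the left by the normalizer of $\mathcal I$. This reduces us to $S_m=S^a(w_0\tw_1)$, with $\omega=0$, $\tw_1\in W_a$ and $\tw_1(A_0)=A_m$. For $m=0$ this is the flag variety, and the claim is clear.

Let $m\ge1$. Then $h_\omega\le2$ for the original $\omega$. So, after translation, no root takes a value in $\{0,\pm1,\pm2,\pm3\}$ on $a$. Subtracting a scalar, we may assume that $a\in\mathfrak{sp}_4$.

Let $L_0=\overline\F[\![v]\!]^4$. A point of the neutral component of $\Fl$ is a self-dual lattice $L$ with a complete symplectic flag $V_\bullet$ in $L/vL$. The condition $(\nabla_a)$ says that $\Gamma=v(v\,d/dv+a)$ preserves $L$, and that the induced endomorphism $\Gamma_L$ of $L/vL$ preserves $V_\bullet$.

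The union of the cells of $(w\tw_1)^*$, for $w\in W$, has the following description: $\dim L/(L\cap L_0)=1$, and the line $\ell=(vL_0+vL)/vL$ lies in $V_m$ but not in $V_{m-1}$. For $w\ne w_0$, the alcove $wA_m$ lies in one of the strips in (F3). So $S_m$ is the only four-dimensional component of the closure of the $(\nabla_a)$-locus in this union. We examine it near the fixed lattices.

\emph{The four fixed lattices other than $L_0$.} By symmetry consider $L_1=\langle v^{-1}e_1,e_2,e_3,ve_4\rangle$. The nearby lattices with $\dim L/(L\cap L_0)=1$ are $L=u(1+cvE_{41})L_1$, with $u$ in the unipotent radical of the opposite Klingen parabolic. Write $\Ad(u^{-1})a=a+n$. The map $u\mapsto n$ is an isomorphism onto the Lie algebra of that radical. In these coordinates $\Gamma$ becomes
\[
v\bigl(v\,d/dv+a+n+cv(1+a_{44}-a_{11})E_{41}\bigr).
\]
This operator preserves $L_1$ if and only if $n_{41}=0$. It then sends $v^{-1}e_1$ to $n_{21}e_2+n_{31}e_3+c(1+a_{44}-a_{11})ve_4$ modulo $vL_1$. So $L\mapsto\Gamma_L$ identifies the $\Gamma$-stable lattices in this chart with the nilradical $\mathfrak n_\ell$ of the stabilizer of $\ell$.

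The pairs consisting of an element of $\mathfrak n_\ell$ and a flag preserved by it form the union of the conormal bundles of the orbits of this stabilizer. Over the chart, $S_m$ is therefore the conormal bundle of the smooth $m$-dimensional variety $\{V_\bullet\mid\ell\subset V_m\}$. Its tangent weights are those of the flag variety with $4-m$ signs changed. This proves the claim for $1\le d(0,Z)\le m$.

\emph{The lattice $L_0$.} The nearby lattices with $\dim L/(L\cap L_0)\le1$ are $(1+v^{-1}Y)L_0$, where $Y=\langle y,\cdot\rangle y$ has rank at most one. Here $\ell=\langle y\rangle$, and $\Gamma$ becomes
\[
v(v\,d/dv+a)+[a,Y]-Y-v^{-1}YaY.
\]
The lattice is stable if and only if $\langle y,ay\rangle=0$. Then $\Gamma_L=\langle y,\cdot\rangle y'+\langle y',\cdot\rangle y$, where $y'=(a-\frac12)y$. For general $y$ on the quadric, the stable flags form three lines:
\[
V_1=\langle y\rangle,\qquad V_2=\langle y,y'\rangle,\qquad V_1=\langle y'\rangle.
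\]
These sweep out $S_1$, $S_2$ and $S_3$, respectively.

In this chart $S_1$ is the total space of $\Sym^2V_1$ over a smooth divisor in the flag variety. The divisor contains all fixed flags and has normal bundle $(\Sym^2V_1)^{-1}$. So exactly one tangent weight changes sign, and the coefficient is $-\sgn(Z)$. The same holds for $S_3$, using $y'$ as the coordinate.

Finally, consider the smooth threefold of pairs $(\langle y\rangle,V_\bullet)$ with $y,ay\in V_2$. It is cut out in $\mathbf P(V_2)$ by a section of $\mathrm{Hom}(\langle y\rangle,V_4/V_2)$. The total space of $\Sym^2\langle y\rangle$ over it maps properly and birationally onto our chart of $S_2$. A fixed flag, with weights $\chi_1,\chi_2$ on $V_2$, has two fixed preimages. The coefficient at this flag is $\sgn(Z)$ times
\[
\frac{2\chi_1(\chi_1+\chi_2)}{(\chi_2-\chi_1)\,2\chi_1}+\frac{2\chi_2(\chi_1+\chi_2)}{(\chi_1-\chi_2)\,2\chi_2}=0.\qedhere
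\]
\end{proof}

\begin{cor}\label{cor:mult}
The multiplicity of $S(P_k,m)$, and of $S(P'_k,m)$, in $\cE(\eta,a)$ is $2$ if $m=0$ and $k\ge2$. It is $1$ otherwise.
\end{cor}
\begin{proof}
Call these multiplicities $e_{km}$ and $e'_{km}$. We compare the coefficients of $Z_{k,i}$ in \eqref{eq:class}, using Lemma \ref{lem:table} and Proposition \ref{prop:mult}.

For $k=0,1,2,3$, the alcove $Z_{k,k}$ is $w\eta+A_0$ with $w\eta=(-2,1)$, $(-1,-2)$, $(-1,2)$, $(-2,-1)$. The signs of $w$ are $-,-,+,+$. This gives $e_{kk}=1$, and $e'_{kk}=1$ by the mirror symmetry. The other six alcoves have coefficient zero in \eqref{eq:class}. They give
\begin{gather*}
e_{10}=e_{11},\qquad e_{21}=e_{22},\qquad e_{32}=e_{33},\qquad e_{20}=e_{21}+e'_{22},\\
e_{31}=e_{32}-e_{33}+e_{11},\qquad e_{30}=e_{31}+e_{33}-e_{11}+e_{22}.
\end{gather*}
These equations and their mirror images have the stated solution.
\end{proof}

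\subsection{Explicit Breuil--M\'ezard cycles}
Let $\cZ^{\lambda,\tau}$ be the cycle of $\cX^{\lambda+\eta,\tau}_\F$. Feng--Le Hung \cite{FLH} construct Breuil--M\'ezard cycles for $(2h_\lambda+6)$-generic types. Le Hung and Lin have announced that those cycles are given by \eqref{eq:Z}; see \cite[\S3.5]{LLHL}. We need a wider range of types, and our proof uses neither result.

\begin{thm}\label{thm:BM}
If $\lambda$ is dominant and $\tau$ is $(h_\lambda+5)$-generic, then
\[
\cZ^{\lambda,\tau}=\sum_\nu m_\lambda(\nu)\cZ^{0,\tau_\nu}=\sum_\sigma[\osig(\lambda,\tau):\sigma]\,\cZ_\sigma.
\]
\end{thm}
\begin{proof}
First let $\lambda=0$. Consider the component with label $(\omega_j,m_j)_j$. Its coefficient in $\sum_{\sigma\in\JH(\osig(\tau))}\cZ_\sigma$ is $2^n$, where $n$ counts the $j$ for which $m_j=0$ and $(\omega_j,2)$ is a label. By Theorem \ref{thm:compare}(2), (F4) and Corollary \ref{cor:mult}, this is also its multiplicity in $\cZ^{0,\tau}$.

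In general each $\tau_\nu$ is $5$-generic, so \eqref{eq:tensor} gives the second equality. For the first, twist so that the entries of $\lambda$ lie in $[0,h_\lambda]$, and take $h=h_\lambda+3$. We have an equality of cycles in $\Fl^a$:
\[
\cE(\lambda+\eta,a)=\sum_\nu m_\lambda(\nu)\,\cE(\eta,a+s^{-1}\nu)\,v^{s^{-1}\nu}.
\]
Indeed, at each embedding both sides have the same image under $\cl$, by \eqref{eq:class} and the Weyl character formula.

By Theorem \ref{thm:compare}(2), a component of a term on the right defines a component of $\cX^{\eta,\tau_\nu}_\F$ and a component of $\cX_\F^{\lambda+\eta,\tau}$. Since $v^{s^{-1}\nu}\tw(\tau)^*=\tw(\tau_\nu)^*$, their points have the same \'etale $\varphi$-modules. By (F2) they are the same component of the Emerton--Gee stack. So the displayed equality descends to the stack.
\end{proof}

\subsection{Applications to deformation rings}

\begin{prop}\label{prop:connect}
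Let $\rhobar:G_K\to\GSp_4(\F)$ be any continuous representation.
\begin{enumerate}
\item Each lift of $\rhobar$ is $\GSp_4(\overline\Q_p)$-conjugate to a lift of $\rhobar^{\sm}$.
\item Let $\tau$ be $(h_\lambda+5)$-generic, and let $K'/K$ be a finite extension on which $\rhobar$ and $\tau$ become trivial. The restrictions to $G_{K'}$ of all lifts of $\rhobar$ of type $(\lambda+\eta,\tau)$ lie on one irreducible component of the $\GL_4$-valued crystalline lifting ring.
\end{enumerate}
\end{prop}
\begin{proof}
After conjugation, there is a cocharacter $\xi$ of $T^\vee$ with $\rhobar^{\sm}=\lim_{x\to0}\Ad(\xi(x))\rhobar$. Let $\rho$ be a lift, and let $c$ have small positive valuation. Then $\rho'=\Ad(\xi(c))\rho$ is integral and lifts $\rhobar^{\sm}$. This proves (1).

The family $\Ad(\xi(x))\rho$ is defined over the domain $\cO\langle x,y\rangle/(xy-c)$. Indeed, an entry of $\xi$-weight $n$ is $x^n\rho_{il}$ if $n\ge0$, and is $y^{-n}\rho'_{il}$ if $n<0$. These formulas also show that the family is trivial modulo $\varpi$ on $G_{K'}$. So $\rho|_{G_{K'}}$ and $\rho'|_{G_{K'}}$ lie on a common component.

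By Theorem \ref{thm:compare}(1), applied after a twist, all the $\rho'$ lie in one irreducible family. The components of the generic fiber of a crystalline lifting ring are disjoint, so (2) follows.
\end{proof}

We next prove weight elimination, following the strategy of \cite{LLL,DLR}. Fix an $8$-generic presentation of $\rhobar^{\sm}$. Admissibility refers to this presentation.

\begin{lemma}\label{lem:adm}
Suppose that $\rhobar$ is $8$-generic and has a potentially semistable lift of type $(\eta,\tau)$, with $\tau$ tame. Then $\tau$ has an admissible presentation. For this presentation, $\rhobar^{\sm}$ lies over the fixed point $\tw(\rhobar^{\sm},\tau)^*$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:connect}(1), we may assume that $\rhobar$ is semisimple. Its \'etale $\varphi$-module has Frobenius matrices $D_j\tw(\rhobar)_j^*$ with $D_j\in T^\vee(\F)$.

Let $\mathcal B$ be the building of $\GSp_4(\F(\!(v)\!))$. Identify its standard apartment with $X^*(T)\otimes\mathbf R$ so that $\tz^*$ acts as $\tz^{-1}$. On $\mathcal B^\cJ$ use the pseudometric $\dist(x,y)=h_{x-y}$, computed in any apartment containing both points. Frobenius induces a self-map $\Phi$ of $\mathcal B^\cJ$ that multiplies distances by $p$. On the standard apartment it is given by $(\Phi x)_j=\tw(\rhobar)_j^{-1}(px_{j-1})$. Its fixed point $x$ there has $h_x<1$. By genericity, $8/p<\langle x,\alpha^\vee\rangle<1-8/p$ for all $\alpha>0$.

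The reduction of the Breuil--Kisin module of the lift is a tuple of lattices over a tame extension of $\F(\!(v)\!)$. They are self-dual up to scalars and stable under the descent datum, so they define a point $y\in\mathcal B^\cJ$. The height bound gives $\dist(y,\Phi y)\le3$. Hence
\[
p\,\dist(x,y)=\dist(x,\Phi y)\le\dist(x,y)+3.
\]
It follows that $y\in A_0^\cJ$, and that $4/p<\langle y,\alpha^\vee\rangle<1-4/p$ for all $\alpha>0$.

The type of the descent datum on the lattice $y_j$ is recorded by the class of $y_j$ modulo $\tW$. The Frobenius pullback of $y_{j-1}$ has the same type. So $py_{j-1}=\mu'_j+\eta_j+s'_jy_j$ for some pair $(s',\mu')$, and the bounds on $y$ show that this pair is $3$-generic. These are the equations satisfied by the lattices of a Breuil--Kisin module with presentation $(s',\mu')$, in the bases of (F2). Thus $(s',\mu')$ is a presentation of $\tau$, and our bases come from an eigenbasis.

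The resulting matrices are $A_j=D_j\tw(\rhobar,\tau)_j^*$. They lie in the special fiber of the Pappas--Zhu model for $\eta$, whose fixed points are given by $\Adm(\eta)$ \cite[\S3.1]{LLHL}.
\end{proof}

\begin{prop}\label{prop:elim}
Let $\rhobar$ be $8$-generic and let $\sigma$ be a Serre weight.
\begin{enumerate}
\item Suppose that $\rhobar$ has a potentially semistable lift of type $(\eta,\tau)$ for every $3$-generic or tame principal series type $\tau$ with $\sigma\in\JH(\osig(\tau))$. Then $\sigma\in W^?(\rhobar^{\sm})$.
\item If $\sigma\in\JH(\osig(\tau))$ for a $5$-generic $\tau$, and $\rhobar\in|\cZ_\sigma|$, then $\sigma\in W^?(\rhobar^{\sm})$.
\item If $\sigma\in W^?(\rhobar^{\sm})$, then $\rhobar^{\sm}\in\cC_\sigma$.
\end{enumerate}
\end{prop}
In (1), $\sigma(\tau)$ means the full induced representation when $\tau$ is a principal series type.
\begin{proof}
(1) The weight $\sigma$ occurs in some principal series type $\tau$, which is admissible by Lemma \ref{lem:adm}. Let $\sigma$ correspond to $(\tw_1,\tw_2)$. Write $\tw(\rhobar^{\sm},\tau)=(w\tw_2)^{-1}\tw'$ with $w\in W$ and $\tw'\in\tW^+$.

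For $y\le w_0\tw_h\tw_1$, define $\tau_y$ by $\tw(\rhobar^{\sm},\tau_y)=y^{-1}\tw'$. These $y$ are the left $W$-translates of the dominant elements below $\tw_h\tw_1$. So $\sigma\in\JH(\osig(\tau_y))$ whenever $\tau_y$ is $3$-generic.

Suppose that $\tau_y$ is admissible, and that $y'$ in the same Bruhat interval differs from $y$ by a simple affine reflection on the right. Then $h_{y(0)-y'(0)}\le2$, so $\tau_{y'}$ is $3$-generic. By Lemma \ref{lem:adm} it has an admissible presentation. This must be the given one, since compatible lowest alcove presentations are unique \cite[\S2.3]{MLM}.

Starting from $y=w\tw_2$, we deduce that all $\tau_y$ are admissible. In particular $(\tw_h\tw_1)^{-1}w_0\tw'\in\Adm(\eta)$. By \cite[Proposition 2.1.6]{MLM}, this is equivalent to $\tw'\uparrow\tw_1$. So $\sigma$ is the element of $W^?(\rhobar^{\sm})$ given by $(\tw',\tw_1)$.

(2) Say $\rhobar\in\cC_{\sigma'}\subset|\cZ_\sigma|$. Since $\cC_{\sigma'}$ is closed, it contains $\rhobar^{\sm}$. By Theorem \ref{thm:BM} it lies in the flat stack $\cX^{\eta,\tau}$, so Lemma \ref{lem:adm} applies. By Proposition \ref{prop:mult}, $\sigma'$ satisfies \eqref{eq:W?}. The label of $\sigma$ is obtained by increasing some $m_j$, so $\sigma$ satisfies \eqref{eq:W?} too.

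(3) Choose an admissible $\tau$ containing $\sigma$. By \eqref{eq:W?} and Proposition \ref{prop:mult}, $\tw(\rhobar^{\sm},\tau)^*$ lies on the variety attached to $\sigma$. Now apply Theorem \ref{thm:BM}, (F4) and (F2).
\end{proof}

\section{Applications}

\subsection{Global setup}
Let $\rbar$ be automorphic and satisfy the Taylor--Wiles conditions of \cite[\S4.1]{LLHL}: it is absolutely irreducible, odd, vast and tidy. Assume that $\rhobar=\rbar_p$ is $8$-generic, so that $p\ge37$.

Fix a level $U=\prod U_v$ with $U_v\subset\GSp_4(\cO_{F_v})$, with equality for $v|p$, and with $U^p$ neat and sufficiently small. Let $S$ be a finite set containing the places above $p$ and those where $U$ or $\rbar$ ramifies. Let $\psi$ be a geometric lift of the similitude character of $\rbar$ whose associated central character $\chi$ is compatible with $U^p$.

From now on, deformation rings have similitude $\psi$. As $p>2$, this only removes one formal variable at each place. We write $\cZ_\sigma(\rhobar)$ and $\cZ^{\lambda,\tau}(\rhobar)$ for the pullbacks of our cycles to $\Spec R^\square_{\rhobar}/\varpi$. The second is the cycle of $R_{\rhobar}^{\lambda+\eta,\tau}/\varpi$.

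We use the patching construction of \cite[\S\S4.2, 4.3]{LLHL} and \cite[\S5.4]{Lee}, in which tameness of $\rhobar$ plays no role. Let $R^p$ be the power series ring over $\widehat\bigotimes_{v\in S,v\nmid p}R^\square_v$ chosen there, and put $R_\infty=R^p\widehat\otimes R^\square_{\rhobar}$. The construction gives a power series ring $S_\infty\to R_\infty$ with augmentation ideal $\mathfrak a$. It also gives an exact functor $M_\infty$ from $\cO$-finite $U_p$-representations with the given central character to finite $R_\infty$-modules. These have the following properties.
\begin{enumerate}
\item[(P1)] $M_\infty(V)/\mathfrak a$ is dual to the middle degree cohomology of level $U$ with coefficients in $V^\vee$ and central character $\chi$, localized at $\rbar$. The cohomology in other degrees vanishes. The ring $R_\infty/\mathfrak a$ surjects onto the global deformation ring, through which it acts.
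\item[(P2)] $M_\infty(\sigma^\circ(\lambda,\tau))$ is finite free over $S_\infty$. It is zero or maximal Cohen--Macaulay over $R^p\widehat\otimes R_{\rhobar}^{\lambda+\eta,\tau}$. For $\sigma\in\JH(\osig(\lambda,\tau))$, the module $M_\infty(\sigma)$ is zero or maximal Cohen--Macaulay over the special fiber of this ring.
\item[(P3)] The functors for different $\psi$ can be chosen to agree on representations over $\F$. The same holds for the variants with characters $\zeta\equiv1\bmod\varpi$ at places of Iwahori level.
\end{enumerate}
We write $[M]$ for the cycle of such a module $M$. The components of $\Spec R^p\widehat\otimes R_{\rhobar}^{\lambda+\eta,\tau}$ are products $\cC^p\times\cC_p$. The next lemma follows the computation in \cite[\S4.5]{LLHL}.

\begin{lemma}\label{lem:rank}
Let $\tau$ be $5$-generic. Let $r$ be an automorphic lift of type $(\lambda+\eta,\tau)$ and similitude $\psi$ that is unramified outside $S$. Then $r$ is a regular point of $\Spec R^p\widehat\otimes R_{\rhobar}^{\lambda+\eta,\tau}$, so it lies on a unique $\cC^p\times\cC_p$. The dimension $n(\cC^p)$ of the fiber of $M_\infty(\sigma^\circ(\lambda,\tau))$ at $r$ depends only on $\cC^p$, and not on $r$, $\lambda$ or $\tau$.
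\end{lemma}
\begin{proof}
The local parameters $\phi_v$ of $r$ are pure. This gives regularity away from $p$ \cite[Theorem 2.7.1, Lemma 7.1.3]{BCGP}. At $p$, the generic fiber is regular \cite[Theorem 3.3.8]{BG}.

Let $\Pi_v$ be the direct sum of the members of the $L$-packet of $\phi_v$. Since $r$ is irreducible, each member of its global packet is automorphic with multiplicity one \cite[Theorem 2.9.3]{BCGP}. The packet at each real place contributes a factor $4$ to cohomology. For $v|p$, the type $\sigma(\tau_v)$ occurs once in $\Pi_v$ \cite[Theorem 2.4.1]{Lee}. By (P1), the dimension is
\[
4^{[F:\Q]}\prod_{v\in S,\,v\nmid p}\dim\Pi_v^{U_v}.
\]

It remains to show that, for $v\nmid p$, the restriction of $\Pi_v$ to $\GSp_4(\cO_{F_v})$ depends only on the component through $\phi_v$. Let $T_\phi$ be a maximal torus in the centralizer of $\phi_v$. Then $\phi_v$ is a discrete parameter for the Levi subgroup centralizing $T_\phi$. As $\phi_v$ is essentially tempered, $\Pi_v$ is induced from the sum of the members of that discrete packet \cite{GT}. So the restriction is the same for any two pure parameters that differ by an unramified $T_\phi$-valued twist.

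Consider all Weil--Deligne parameters whose Frobenius semisimplification is conjugate to an unramified $T_\phi$-valued twist of $\phi_v$. By conjugacy of semisimple elements in a component of a reductive group, they are obtained as follows: multiply Frobenius by an element of the connected centralizer of inertia and monodromy, and then conjugate. They therefore form an irreducible constructible set of dimension $\dim\GSp_4$. This is the dimension of the space of parameters, so the set is dense in the unique component through $\phi_v$. Two such sets are equal or disjoint, which proves the claim.
\end{proof}

\subsection{Supports of patched modules}
In this subsection $\tau$ is $(h_\lambda+5)$-generic, and $M=M_\infty(\sigma^\circ(\lambda,\tau))$.

\begin{lemma}\label{lem:all}
If the support of $M$ contains $\cC^p\times\cC_p$, then it contains $\cC^p\times\cC'_p$ for every component $\cC'_p$. The same holds for the variants with characters $\zeta$.
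\end{lemma}
\begin{proof}
By (P2), $\cC^p\times\cC_p$ surjects onto $\Spec S_\infty$, so it contains an automorphic point $r_0$. Choose a solvable CM extension $L/F$ that is linearly disjoint from $\overline F^{\ker\rbar}(\zeta_p)$. We require that the places above $S$ split in $L/L^+$, and that $\rbar$ and $\tau$ become trivial at these places.

Let $R_F$ be the $\GSp_4$-valued deformation ring of $\rbar$, unramified outside $S$, with local conditions $\cC^p\times\cC_p'$. Let $R_L$ be the polarized $\GL_4$-valued deformation ring over $L$ whose local conditions are the components through $r_0|_{G_L}$. Restriction gives a map $R_L\to R_F$. Away from $p$, this holds because $\cC^p$ is irreducible and $r_0|_{G_L}$ is pure, so lies on unique local components. Above $p$, it holds by Proposition \ref{prop:connect}(2).

The representation $\rbar|_{G_{L(\zeta_p)}}$ is absolutely irreducible, $\zeta_p\notin L$, and $p\ge10$. So the minimal lifting theorems \cite[Theorems 2.3.1, 2.3.2]{BLGGT} apply. They show that $R_L$ is finite over $\cO$ and that its characteristic zero points are automorphic.

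We now use the argument of Khare--Wintenberger, as in \cite[\S7]{GG}. The ring $R_F$ is finite over $R_L$. It has dimension at least one because $\rbar$ is odd \cite[\S4]{BG}. So it has a characteristic zero point $r_1$. This point is automorphic by solvable descent and \cite[Theorem 2.9.3]{BCGP}.

By Lemma \ref{lem:rank}, whose proof also applies with $\zeta$, the fibers of $M$ at $r_0$ and $r_1$ have the same dimension. So $r_1$ lies in the support, and $\cC^p\times\cC_p'$ is the only component through it.
\end{proof}

\begin{prop}\label{prop:full}
Suppose that $\rbar$ has an automorphic lift $r_0$ of type $(\lambda+\eta,\tau)$ and similitude $\psi$.
\begin{enumerate}
\item Every lift $r$ of this type and similitude that is unramified almost everywhere is automorphic.
\item We have $[M/\varpi]=Z^p\times\cZ^{\lambda,\tau}(\rhobar)$, where $Z^p$ is the specialization of $\sum_{\cC^p} n(\cC^p)\,\cC^p$.
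\end{enumerate}
\end{prop}
\begin{proof}
We use Taylor's Ihara avoidance \cite{Ta}, as in \cite[\S6.3]{Lee}. Lemma \ref{lem:all} takes the place of irreducibility at $p$.

Let $S'$ consist of the places prime to $p$ that lie in $S$ or at which $r_0$ or $r$ ramifies. Choose a solvable totally real extension $F_1/F$ that preserves the Taylor--Wiles conditions and in which the places above $p$ split. At each place $w$ above $v\in S'$, we require that $\rbar$ is trivial, that $q_w\equiv1\bmod p$, and that all lifts of $\rbar|_{G_{F_v}}$ become unipotently ramified. Take Iwahori level at these places. Add an auxiliary place with formally smooth lifting ring to make the level neat.

Patching over $F_1$ gives a module $M^1$ for the trivial characters, and a module $M^\zeta$ for characters $\zeta$ in general position. Let $R^{p,1}$ and $R^{p,\zeta}$ be the corresponding rings away from $p$. The two modules agree modulo $\varpi$, and so do the two rings. Moreover, $\Spec R^{p,\zeta}$ is irreducible, and each component of $\Spec R^{p,1}/\varpi$ lies on a unique component of $\Spec R^{p,1}$ \cite[\S7.4]{BCGP}.

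The base change of $r_0$ shows that $M^1\ne0$, hence $M^\zeta\ne0$. By Lemma \ref{lem:all}, $M^\zeta$ has full support. So $M^1/\varpi$ has full support. Each component of $\Spec R^{p,1}$ therefore occurs in the support of $M^1$ together with some component at $p$. By Lemma \ref{lem:all} again, $M^1$ has full support.

By (P1), the corresponding deformation ring over $F_1$ is finite over $\cO$, and its characteristic zero points are automorphic. Solvable descent gives (1). This finiteness also shows, as in the previous proof, that each $\cC^p\times\cC_p$ over $F$ contains a global point. That point is automorphic. So $M$ has generic rank $n(\cC^p)$ on $\cC^p\times\cC_p$, by (P2) and Lemma \ref{lem:rank}. Specializing cycles \cite[\S2.2]{EG} gives (2).
\end{proof}

\subsection{The main result}

\begin{thm}\label{thm:SWC}
Suppose that $\rbar$ is automorphic and satisfies the Taylor--Wiles conditions, and that $\rhobar=\rbar_p$ is $8$-generic. Then $W(\rbar)=\{\sigma\in W^?(\rhobar^{\sm})\mid\rhobar\in|\cZ_\sigma|\}$. If $\rhobar$ is tame, then $W(\rbar)=W^?(\rhobar)$.
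\end{thm}
\begin{proof}
The set $W(\rbar)$ is nonempty \cite[\S4.1]{LLHL}, and shrinking $U^p$ does not remove modular weights. So it suffices to determine the weights at each sufficiently small level $U$ at which some weight $\sigma_0$ is modular.

We use the Hodge types $\eta$ and $2\eta$. For these, take $\psi$ to be $\epsilon^3$ and $\epsilon^6$, respectively, times a character of order prime to $p$; here $\epsilon$ is the cyclotomic character. The two choices of $\psi$ differ by the square of a character that is trivial modulo $\varpi$ and unramified away from $p$. Twisting by this character identifies the two rings $R^p$ and preserves the numbers $n(\cC^p)$. So the cycle $Z^p$ is the same for both. By (P3), so are the modules $M_\infty(\sigma)$.

Suppose that $M_\infty(\sigma)\ne0$. By exactness and local-global compatibility, $\sigma$ satisfies the hypothesis of Proposition \ref{prop:elim}(1). Hence $\sigma\in W^?(\rhobar^{\sm})$. This applies in particular to $\sigma_0$.

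Let $(s,\mu)$ be an $8$-generic presentation of $\rhobar^{\sm}$, and fix $s'\in W$. The character $\eta+w_0\eta$ pairs trivially with all coroots. So the type $\tau$ with presentation $(s',\mu-\eta-w_0\eta)$ is $8$-generic, and $8=h_\eta+5$. For each weight $\nu$ of $W(\eta)$ we have $\nu+w_0\nu=\eta+w_0\eta$, so
\[
\tw(\tau_\nu)=t_{\mu+\eta-w_0\nu}s'.
\]
By \eqref{eq:close}, the $\tau_\nu$ include all admissible types with Weyl part $s'$. By Lemma \ref{lem:comb}(1), one of them contains $\sigma_0$. Hence $M_\infty(\osig(\eta,\tau))\ne0$ by \eqref{eq:tensor}.

Proposition \ref{prop:full} and Theorem \ref{thm:BM} now show that $Z^p\ne0$, and that
\[
\sum_\nu m_\eta(\nu)[M_\infty(\osig(\tau_\nu))]=Z^p\times\cZ^{\eta,\tau}(\rhobar)=\sum_\nu m_\eta(\nu)\,Z^p\times\cZ^{0,\tau_\nu}(\rhobar).
\]
By Proposition \ref{prop:full} again, each $[M_\infty(\osig(\tau_\nu))]$ is either zero or $Z^p\times\cZ^{0,\tau_\nu}(\rhobar)$. All these cycles are effective, so the equality holds term by term. Varying $s'$, we obtain
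\[
\sum_{\sigma\in\JH(\osig(\tau'))}\bigl([M_\infty(\sigma)]-Z^p\times\cZ_\sigma(\rhobar)\bigr)=0
\]
for every admissible $\tau'$.

If $\sigma\notin W^?(\rhobar^{\sm})$, then both terms of the summand vanish, by Proposition \ref{prop:elim}(1) and (2). So Lemma \ref{lem:comb}(2) gives
\[
[M_\infty(\sigma)]=Z^p\times\cZ_\sigma(\rhobar)\qquad\text{for all }\sigma\in W^?(\rhobar^{\sm}).
\]
By (P1) and (P2), $\sigma$ is modular of level $U$ if and only if this cycle is nonzero. That holds if and only if $\rhobar\in|\cZ_\sigma|$.

Finally, a tame generic $\rhobar$ is semisimple. So the last assertion follows from Proposition \ref{prop:elim}(3).
\end{proof}

\subsection{Modularity lifting}

\begin{thm}\label{thm:MLT}
Let $\rbar$ be as in Theorem \ref{thm:SWC}. Let $r:G_F\to\GSp_4(\cO)$ be a lift that is unramified almost everywhere and potentially crystalline of type $(\lambda+\eta,\tau)$ above $p$, where $\lambda$ is dominant and $\tau$ is tame and $(h_\lambda+5)$-generic. Then $r$ is automorphic.
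\end{thm}
\begin{proof}
The existence of $r$ shows that $\cZ^{\lambda,\tau}(\rhobar)\ne0$. By Theorem \ref{thm:BM}, there is a constituent $\sigma$ of $\osig(\lambda,\tau)$ with $\rhobar\in|\cZ_\sigma|$. It occurs in a $5$-generic type $\tau_\nu$. So it is modular, by Proposition \ref{prop:elim}(2) and Theorem \ref{thm:SWC}.

Take $\psi$ to be the similitude character of $r$, and take $U^p$ small enough. By exactness, $M_\infty(\sigma^\circ(\lambda,\tau))\ne0$. So $\rbar$ has an automorphic lift of type $(\lambda+\eta,\tau)$ and similitude $\psi$. Proposition \ref{prop:full}(1) completes the proof.
\end{proof}

\end{document}
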